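# Stationary measures of mean-zero exclusion processes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the exclusion process on $\mathbb Z^d$ with an irreducible, translation-invariant kernel of mean zero and finite variance. We prove that, in every dimension, all stationary measures are mixtures of homogeneous Bernoulli measures. No spatial symmetry of the measure is assumed. We also prove convergence to the Bernoulli measure from every initial state that has an asymptotic density. For $d\ge3$ we show that changing finitely many rates has no global effect. The proof is a De Giorgi iteration on probability measures.

## 1. Introduction

Let $X=\{0,1\}^{\mathbb Z^d}$, and let $S(t)$ be the semigroup with generator
$$\mathcal Lf(\eta)=\sum_{x,y}p(y-x)\,\eta_x(1-\eta_y)\,[f(\eta^{xy})-f(\eta)],$$
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. Throughout, $p:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ satisfies
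$$\sum_z zp(z)=0,\qquad \sum_z|z|^2p(z)<\infty,\qquad \operatorname{supp}p\text{ generates the group }\mathbb Z^d .$$
The Bernoulli product measures $\nu_\rho$, $0\le\rho\le1$, are stationary. The basic question is whether there are other extremal stationary measures.

### Previous results

- For symmetric kernels, Liggett and Spitzer found all stationary measures and their domains of attraction [L85, Ch. VIII]. They used duality, which is unavailable without symmetry.
- Liggett [L76] showed that translation-invariant stationary measures are mixtures of the $\nu_\rho$. For $d=1$ and mean zero he removed the assumption of translation invariance, using only a first moment. For $d=1$ with drift, see [BLM]. One-dimensional convergence theorems are in [Mo, BM].
- For $d\ge2$, Bramson and Liggett [BL] treated product measures, and measures invariant under all translations orthogonal to a given vector. They describe the general situation as "largely a mystery". Amir, Bahadoran, Busani and Saada [ABBS] treat multilane systems and record the problem on $\mathbb Z^d$ as open.
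- The entropy method of Holley and Stroock [HS] needs no spatial symmetry, but is confined to $d\le2$. The hydrodynamic limit for mean-zero kernels [X] concerns spatial averages, and does not identify the law near a given site.
- Jung [J] asked when a local change of the rates affects the process globally. For transient symmetric kernels he showed that it does not. On $\mathbb Z$ he showed that it can.

### New results

An *eternal solution* is a family $(\mu_t)_{t\in\mathbb R}$ of probability measures on $X$ with $\mu_sS(t-s)=\mu_t$ for all $s\le t$.

**Theorem 1.** *In every dimension, every stationary measure is a mixture of the $\nu_\rho$. More generally, every eternal solution is constant in time and equal to such a mixture.*

To my knowledge this was not known for any non-symmetric kernel in dimension $d\ge3$.

**Theorem 2.** *(a) For arbitrary initial laws $\mu^k$ and times $t_k\to\infty$, every limit point of $\mu^kS(t_k)$ is a mixture of the $\nu_\rho$.*

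*(b) Suppose that $L^{-d}\sum_x\phi(x/L)(\eta_x-\rho)\to0$ in $\mu$-probability as $L\to\infty$, for every $\phi\in C_c(\mathbb R^d)$. Then $\mu S(t)\to\nu_\rho$.*

Part (b) covers, for example, all translation-ergodic laws and all periodic configurations.

For the next theorem, let $\bar p(x,y)\ge0$ agree with $p(y-x)$ for all but finitely many pairs. Let $\bar S(t)$ be its exclusion semigroup, and let $\tau_x$ denote translation.

**Theorem 3.** *(a) If $\bar\mu$ is stationary for $\bar S$, every limit point of $\tau_x\bar\mu$ as $|x|\to\infty$ is a mixture of the $\nu_\rho$.*

*(b) If $d\ge3$, then for every $\rho$ and every local function $f$,*
$$\lim_{|x|\to\infty}\ \sup_{t\ge0}\ \big|\nu_\rho\bar S(t)(\tau_xf)-\nu_\rho(f)\big|=0 .$$
*In particular, for each $\rho$ there is an $\bar S$-stationary measure whose distant translates converge to $\nu_\rho$.*

Part (b) answers Jung's question for these non-symmetric kernels. We do not treat nonzero drift or infinite variance, and we do not claim uniqueness in Theorem 3(b).

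### Method

Theorem 1 is a Liouville theorem, and we follow the plan of De Giorgi's regularity theory [DG]. A weighted relative entropy replaces the $L^2$ norm, and Section 3 proves the corresponding energy inequality.

De Giorgi's truncation $u\mapsto u\wedge\rho$ has two substitutes. One truncates conditional probabilities in a sequential coupling, of the kind used by Marton [Ma]. The other minimizes entropy among the measures stochastically below a given one. They give the two De Giorgi lemmas, in Sections 4 and 5. Sections 6–8 deduce the theorems.

## 2. Preliminaries

Constants $c,C>0$ depend only on $d$ and $p$ unless stated otherwise. We write $|x|$ for the $\ell^1$ norm, $\Lambda_r=\{x:|x|\le r\}$, and $\lambda_\Lambda$ for the marginal of $\lambda$ on $\Lambda$. Convergence of measures is weak convergence.

### Stochastic order

Write $\lambda\preceq\mu$ for stochastic domination. We use these standard facts [L85, Chs. I, II, VIII].

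- $\lambda\preceq\mu$ if and only if there is a coupling with $\zeta\sim\lambda$, $\eta\sim\mu$ and $\zeta\le\eta$.
- Exclusion semigroups are Feller and preserve $\preceq$.
- The holes $1-\eta$ form an exclusion process with the reversed kernel.

Define
$$\Gamma(\lambda,\mu)=\sup\{\lambda(f)-\mu(f):\ f:X\to[0,1]\text{ continuous and increasing}\}.$$
Then $\Gamma(\lambda,\mu)=0$ if and only if $\lambda\preceq\mu$. The function $\Gamma$ satisfies the triangle inequality and is lower semicontinuous. It does not increase when $S(t)$ is applied to both arguments. For any coupling, $\Gamma(\lambda,\mu)\le\mathbb P(\zeta\not\le\eta)$.

### Weighted entropy

For real $L\ge1$, let $\psi_L(x)=Z_L^{-1}e^{-|x|/L}$ be normalized to have sum one, so that $Z_L\asymp L^d$. Put
$$\langle g_x\rangle=\langle g_x\rangle_L=\sum_x\psi_L(x)g_x .$$
We often use $\psi_L(x+z)\le e^{|z|/L}\psi_L(x)$. For integers $r\ge0$ let $w_r=Z_L^{-1}(e^{-r/L}-e^{-(r+1)/L})$. Then $\psi_L(x)=\sum_{r\ge|x|}w_r$.

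Let $\varphi(a,b)=a\log(a/b)-a+b$ and $h(q|\rho)=\varphi(q,\rho)+\varphi(1-q,1-\rho)$, for $0<\rho<1$. The inequality $\log t\le t-1$ gives
$$(\sqrt a-\sqrt b)^2\le\varphi(a,b)\le\frac{(a-b)^2}{b}.\tag{1}$$
Consequently
$$(\sqrt q-\sqrt\rho)^2\le h(q|\rho)\le\frac{(q-\rho)^2}{\rho(1-\rho)}\le\frac{9}{1-\rho}(\sqrt q-\sqrt\rho)^2,\tag{2}$$
where the last inequality requires $q\le4\rho$.

Enumerate $\mathbb Z^d$ so that $|x|$ is nondecreasing. Let $\mathcal F_x$ be generated by the occupation variables strictly preceding $x$. For a law $\lambda$, put
$$\pi_x=\lambda(\eta_x=1\mid\mathcal F_x),\qquad v_x=\frac{\mathbb E(\pi_x-\rho)^2}{\rho(1-\rho)},$$
$$H_L(\lambda|\rho)=\langle\mathbb E\,h(\pi_x|\rho)\rangle,\qquad H^-_L(\lambda|\rho)=\langle\mathbb E\,h(\pi_x\wedge\rho|\rho)\rangle,\qquad V_L(\lambda|\rho)=\langle v_x\rangle .$$
The chain rule for relative entropy gives
$$H_L(\lambda|\rho)=\sum_rw_r\operatorname{Ent}(\lambda_{\Lambda_r}|\nu_\rho).$$

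**Lemma 4 (sequential sampling).** *Let $q_x\in[0,\rho]$ be $\mathcal F_x$-measurable for each $x$. There is a law $\lambda'\preceq\nu_\rho$ with*
$$H_L(\lambda'|\rho)\le\langle\mathbb E_\lambda h(q_x|\rho)\rangle_L\ \text{ for all }L,\qquad\Gamma(\lambda',\lambda)\le\lambda(q_x>\pi_x\text{ for some }x).$$
*In particular, $q_x=\pi_x\wedge\rho$ gives $\lambda'\preceq\lambda$ and $H_L(\lambda'|\rho)\le H_L^-(\lambda|\rho)$.*

*Proof.* Take independent uniform variables $U_x$, and generate $\eta\sim\lambda$ recursively by $\eta_x=1\{U_x\le\pi_x\}$. Let $\lambda'$ be the law of $\zeta_x=1\{U_x\le q_x\}$. Given the preceding values of $\zeta$, the probability that $\zeta_x=1$ is the conditional expectation of $q_x$. Jensen's inequality gives the entropy bound. The other claims follow from the coupling. ∎

### A Dirichlet form

Let $\lambda^{xy}$ be the law of $\eta^{xy}$. For $x,y$ in a finite set $\Lambda$, define the Hellinger distance
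$$\delta_\Lambda(x,y)=\Big\|\sqrt{\lambda_\Lambda}-\sqrt{\lambda^{xy}_\Lambda}\Big\|_{\ell^2}\le\sqrt2 .$$
Hellinger distance contracts under taking marginals, so $\delta_\Lambda$ increases with $\Lambda$.

The transposition of the endpoints of a self-avoiding path $x_0,\dots,x_n$ in $\Lambda$ is a product of transpositions along its edges, each used at most twice. By the triangle inequality,
$$\delta_\Lambda(x_0,x_n)\le2\sum_i\delta_\Lambda(x_{i-1},x_i).\tag{3}$$
For $|x-y|\le L$ write $\delta(x,y)=\delta_{\Lambda_{|x|+L}}(x,y)$, and set
$$D_L(\lambda)=\max_{0<|z|\le L}|z|^{-2}\langle\delta(x,x+z)^2\rangle .$$
The functionals $H_L$, $V_L$ and $D_L$ are continuous in $\lambda$. Indeed, the sums defining them converge uniformly, and each term is a continuous function of a finite marginal.

### Block averages

Partition $\mathbb Z^d$ into a grid of cubes of side $\ell$, called blocks, where $4d\ell\le L$. Let $u_x$ be the particle density in the block containing $x$.

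For each $x$, choose $z^+\in\{\pm d\ell e_1\}$ with $|x+z^+|=|x|+d\ell$. Let $Q(x)$ be the block containing $x+z^+$. All its sites come after $x$ and lie within distance $2d\ell$ of $x$. Put
$$\bar\pi_x=\mathbb E[u_{x+z^+}\mid\mathcal F_x].$$
Part (b) below is a version of the two-block estimate of [GPV].

**Lemma 5.** *For every law $\lambda$:*

*(a) $\langle\mathbb E(\sqrt{\pi_x}-\sqrt{\bar\pi_x})^2\rangle\le C\ell^2D_L$.*

*(b) $\langle\mathbb E(\sqrt{u_{x+z}}-\sqrt{u_x})^2\rangle\le C(|z|+\ell)^2D_L+C\ell^{-d}$ for $|z|\le L/2$.*

*(c) $\langle\mathbb E(\sqrt{\pi_x}-\sqrt{u_x})^2\rangle\le C\big(\ell^2D_L+\ell^{-d}+(\ell/L)^d\big)$.*

*Proof.* (a) For $y\in Q(x)$, contraction of Hellinger distance gives
$$\mathbb E\Big(\sqrt{\pi_x}-\sqrt{\mathbb E[\eta_y|\mathcal F_x]}\Big)^2\le\delta(x,y)^2 .$$
Average over $y$, using the convexity of $(a,b)\mapsto(\sqrt a-\sqrt b)^2$. Then sum over $x$ with weights $\psi_L(x)$.

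(b) Take distinct blocks $Q$ and $Q+z'$ with $|z'|\le L/2+d\ell$. Let $U,U'$ be their particle numbers. For $y\in Q$ put
$$\Delta_y=\eta_y-\eta_{y+z'},\qquad G_y=\frac{U-U'-\Delta_y}{U+U'},\qquad Y=\frac{(U-U')^2}{U+U'},$$
with $0/0=0$. Since $\sum_y\Delta_y^2\le U+U'$, we have
$$Y\le1+\sum_y\Delta_yG_y,\qquad\sum_y\Delta_y^2G_y^2\le2Y+2 .$$
The function $g=\Delta_yG_y$ changes sign when $y$ and $y+z'$ are exchanged. By Cauchy–Schwarz, $|\mathbb Eg|\le\delta(y,y+z')(\mathbb Eg^2)^{1/2}$. Hence
$$\mathbb EY\le1+\Big(\sum_y\delta(y,y+z')^2\Big)^{1/2}(2\mathbb EY+2)^{1/2},$$
and so
$$\mathbb E(\sqrt U-\sqrt{U'})^2\le\mathbb EY\le3+2\sum_{y\in Q}\delta(y,y+z')^2 .$$
For fixed $z$, the block of $x+z$ is the block of $x$ shifted by one of at most $2^d$ vectors $z'$, each with $|z'-z|\le d\ell$. Divide by $\ell^d$ and sum over $x$ and these $z'$.

(c) If $|x|\ge d^2\ell$, there is $z^-\in\{\pm d\ell e_i\}$ with $|x+z^-|=|x|-d\ell$. Then $u_{x+z^-}$ is $\mathcal F_x$-measurable, so Jensen's inequality gives
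$$\mathbb E(\sqrt{\bar\pi_x}-\sqrt{u_{x+z^-}})^2\le\mathbb E(\sqrt{u_{x+z^+}}-\sqrt{u_{x+z^-}})^2 .$$
Now use (a) and (b). The remaining sites have total weight at most $C(\ell/L)^d$. ∎

## 3. The energy inequality

**Lemma 6.** *Fix $\kappa\in(0,1]$. For $a,b>0$ let $f(a,b)=\varphi(a,\kappa b)$ and $N(a,b)=|a-\kappa b|/\sqrt{\kappa b}$. Then $f\le N^2$, and*
$$|f(a,b)-f(a',b')|\le2\max\{N(a,b),N(a',b')\}\big(|\sqrt a-\sqrt{a'}|+|\sqrt b-\sqrt{b'}|\big),$$
$$f(a,b)-f(a',b)\le2N(a,b)\,|\sqrt a-\sqrt{a'}| .$$

*Proof.* The bound $f\le N^2$ is (1). Since $|\log t|\le|t-1|/\sqrt t$, we have $|\partial_af|\le N/\sqrt a$. Also $|\partial_bf|=|\kappa-a/b|\le N/\sqrt b$. Integrating along the segment and using the convexity of $N^2$ proves the first display.

For the second, it suffices to consider $a'$ between $a$ and the minimizer $\kappa b$ of $f(\cdot,b)$. There $N(a',b)\le N(a,b)$. ∎

Put $\beta_L=\sum_{|z|>L}p(z)$. Finite variance gives $L^2\beta_L\to0$.

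Suppose that $\lambda$ charges every cylinder. Let $g_r$ be the density of $\lambda_{\Lambda_r}$ with respect to $\nu_\rho$, and put
$$I_r(x,y)=\mathbb E\Big[\eta_x(1-\eta_y)\log\frac{g_r(\eta^{xy})}{g_r(\eta)}\Big].$$
The time derivative of $\operatorname{Ent}(\lambda_{\Lambda_r}|\nu_\rho)$ under $S(t)$ is $\mathbb E[\mathcal L\log g_r]=\sum_{x,y}p(y-x)I_r(x,y)$.

**Lemma 7.** *For $L\ge L_0(p)$ and all $\rho\in(0,1)$,*
$$\sum_rw_r\sum_{|y-x|\le L}p(y-x)I_r(x,y)\le-cD_L+CL^{-2}V_L,\tag{4}$$
$$\sum_rw_r\sum_{|y-x|>L}p(y-x)I_r(x,y)\le\frac{C\beta_L}{\rho(1-\rho)}.\tag{5}$$

*Proof.* **Step 1: one pair of sites.** Fix $\Lambda=\Lambda_r$ and a pair $(x,y)$ meeting $\Lambda$. On configurations in $\Lambda\cup\{x,y\}$, let $\tilde\lambda$ be $\lambda_\Lambda$ extended by an independent Bernoulli$(\rho)$ variable at any site outside $\Lambda$. Summing over these configurations, define
$$R(x,y)=\sum_{\eta_x=1,\eta_y=0}\varphi\big(\lambda(\eta),\tilde\lambda(\eta)\big),\qquad R'(x,y)=\sum_{\eta_y=1,\eta_x=0}\varphi\big(\lambda(\eta^{xy}),\tilde\lambda(\eta)\big).$$
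We have $g_r(\eta^{xy})/g_r(\eta)=\tilde\lambda(\eta^{xy})/\tilde\lambda(\eta)$ and $a\log(b'/b)=\varphi(a,b)-\varphi(a,b')+b'-b$. Therefore
$$I_r(x,y)=R(x,y)-R'(x,y)+n_y-n_x,\qquad n_x=(\mathbb E\eta_x-\rho)1_\Lambda(x).$$

If both sites lie in $\Lambda$, then $R=0$, and $R'\ge\frac12\delta_\Lambda(x,y)^2$ by (1).

Call the pair *crossing* if exactly one of its sites, say $o$, lies outside $\Lambda$. Each term of $R$ then has the form $\varphi(a,\kappa b)$, where $a=\lambda(\eta_\Lambda,\eta_o)$, $b=\lambda(\eta_\Lambda)$ and $\kappa\in\{\rho,1-\rho\}$. All sites of $\Lambda$ precede $o$. By Jensen's inequality, the sum of $N(a,b)^2$ over these terms is at most
$$\kappa^{-1}\,\mathbb E\big(\mathbb E[\eta_o|\eta_\Lambda]-\rho\big)^2\le v_o .$$
Lemma 6 and Cauchy–Schwarz give
$$0\le R(x,y)\le v_o,\qquad R(y,x)-R'(x,y)\le2\sqrt{v_o}\,\delta_{\Lambda\cup\{o\}}(x,y).$$

Let $\sigma=(y'\,y'')$ be a transposition that preserves $\Lambda$. Then $R(\sigma x,\sigma y)$ equals $R(x,y)$ computed for the law $\lambda^{y'y''}$. So Lemma 6 also gives, for crossing pairs,
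$$|R(\sigma x,\sigma y)-R(x,y)|\le4\sqrt{v_o+v_{\sigma o}}\;\delta_{\Lambda\cup\{o,y',y''\}}(y',y'').\tag{6}$$

Put $F_r(x,y)=R(x,y)-R(y,x)$ for crossing pairs, and $F_r(x,y)=0$ otherwise. We have shown that $I_r\le B_r$, where
$$B_r(x,y)=n_y-n_x+\begin{cases}-\frac12\delta_\Lambda(x,y)^2&\text{if }x,y\in\Lambda,\\ F_r(x,y)+2\sqrt{v_o}\,\delta_{\Lambda\cup\{o\}}(x,y)&\text{if }(x,y)\text{ is crossing},\\0&\text{otherwise.}\end{cases}\tag{7}$$
Note that $|B_r|\le C/(\rho(1-\rho))$. The terms $n_y-n_x$ cancel when summed over all pairs with a fixed difference $y-x$.

For each difference there are at most $2|\Lambda_r|$ crossing pairs, and $\sum_rw_r|\Lambda_r|=1$. This proves (5).

**Step 2: interior pairs.** We claim that
$$\sum_rw_r\sum_{x,y\in\Lambda_r,\ |y-x|\le L}p(y-x)\,\delta_{\Lambda_r}(x,y)^2\ge cD_L .\tag{8}$$
Fix a finite generating set $G\subset\operatorname{supp}p$, and take $L_0$ with $G\subset\Lambda_{L_0}$. For some $C_0\ge1$, each $z$ is joined to $0$ by a self-avoiding path $(z_i)$ in $\Lambda_{C_0|z|}$, with at most $C_0|z|$ steps, all in $\pm G$. For $|z|\le L$ and $r\ge|x|+C_0L$, (3) gives
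$$\delta(x,x+z)^2\le C|z|\sum_i\delta_{\Lambda_r}(x+z_{i-1},x+z_i)^2 .$$
These $r$ have total weight at least $c\psi_L(x)$. Multiplying by $w_r$ and summing over these $r$ and all $x$ proves (8).

**Step 3: crossing pairs.** Consider a set of diameter $s\le L$ containing $x$. The radii $r$ for which $\Lambda_r$ contains some but not all of this set satisfy
$$\sum w_r\le C(s/L)\,\psi_L(x).\tag{9}$$
For these radii, both $\Lambda_r$ and the set lie in $\Lambda_{|x|+L}$.

Write $\Theta=L^{-1}\sqrt{V_LD_L}$. By (9) and Cauchy–Schwarz, the terms $2\sqrt{v_o}\,\delta$ in (7) contribute at most $C\sum_zp(z)|z|^2\,\Theta\le C\Theta$ to (4).

It remains to bound $\sum_{|z|\le L}p(z)J(z)$, where
$$J(z)=\sum_rw_r\sum_xF_r(x,x+z).$$
We show that $J$ is almost linear. Antisymmetry of $F_r$ gives $J(-z)=-J(z)$, and (9) gives $|J(e_i)|\le CV_L/L$.

Let $z=z'+z''$, with $z',z''\ne0$ and $|z|=|z'|+|z''|\le L$. Consider the sum of $F_r$ around the oriented triangle $x,\ x+z',\ x+z$. It vanishes unless $\Lambda_r$ separates one vertex $y$ from the other two, $y'$ and $y''$. In that case it equals $\pm(F_r(y,y')-F_r(y,y''))$, and the transposition $(y'\,y'')$ preserves $\Lambda_r$. By (6), its absolute value is at most
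$$C(v_y+v_{y'}+v_{y''})^{1/2}\,\delta(y',y'').$$
Summing over $r$ and $x$ with (9) and Cauchy–Schwarz gives
$$|J(z')+J(z'')-J(z)|\le C_1|z|^2\Theta .$$

If $|z|\ge2$, we can choose the splitting so that $|z'|^2+|z''|^2\le\frac59|z|^2$. Induction on $|z|$ then gives
$$\Big|J(z)-\sum_iz_iJ(e_i)\Big|\le3C_1|z|^2\Theta\qquad(|z|\le L).$$
Since $p$ has mean zero, $\big|\sum_{|z|\le L}zp(z)\big|\le\sum_{|z|>L}|z|p(z)\le C/L$. Hence
$$\sum_{|z|\le L}p(z)J(z)\le C\Theta+CL^{-2}V_L .$$
The left side of (4) is thus at most $-cD_L+C\Theta+CL^{-2}V_L$. Young's inequality finishes the proof. ∎

To handle long jumps we use an auxiliary semigroup $S_L(t)$. It keeps the jumps of length at most $L$, and kills each particle at rate $\beta_L$. Couple it with the original process by emptying $x$ whenever the clock of a long jump from $x$ rings. This shows that
$$\lambda S_L(t)\preceq\lambda S(t).$$
The semigroup $S_L$ preserves $\preceq$. Its jump part preserves every $\nu_\rho$, so the Trotter product formula gives $\nu_\rho S_L(t)=\nu_{\rho(t)}$, where $\rho(t)=\rho e^{-\beta_Lt}$.

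The differential inequalities below are meant in integrated form.

**Proposition 8.** *(a) For $L\ge L_0$ and every $\lambda$, $\int_0^{L^2}D_L(\lambda S(t))\,dt\le C$.*

*Now let $0<\rho_*\le\rho\le\rho^*<1$ and $\lambda\preceq\nu_\rho$. There are constants $c,C$ depending only on $p$ and $\rho^*$ such that the following hold for $L\ge L_0(p,\rho_*,\rho^*)$ and $0\le t\le3L^2$.*

*(b) The function $H(t)=H_L(\lambda S(t)|\rho)$ satisfies*
$$H'\le-cD_L(\lambda S(t))+CL^{-2}\big(H+L^{-d-4}+L^2\beta_L/\rho_*\big).$$

*(c) The function $H(t)=H_L(\lambda S_L(t)|\rho(t))$ satisfies*
$$H'\le-cD_L(\lambda S_L(t))+CL^{-2}\big(H+\omega(L)\big),\qquad\omega(L)=L^{-d-4}.$$

It will be essential that $c$ and $C$ do not depend on $\rho_*$.

*Proof.* In (a), set $\rho=1/2$. By continuity we may replace $\lambda$ by $(1-\varepsilon)\lambda+\varepsilon\nu_\rho$. On a bounded time interval, every configuration in $\Lambda_r$ then has probability at least $\varepsilon e^{-C'|\Lambda_r|}$ for some $C'$, since it suffices that no clock touching $\Lambda_r$ rings. The finite-volume entropies are therefore $C^1$, with derivatives growing polynomially in $r$. So we may differentiate term by term.

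Part (a) follows from Lemma 7, because $H_L\le\log2$ and $V_L\le1$ when $\rho=1/2$.

Next we compare $V_L$ with $H_L$ for a law dominated by $\nu_\rho$. Take $\ell=\lceil\sqrt L\rceil$. Where $\pi_x\le4\rho$, use (2). Otherwise use
$$(\pi_x-\rho)^2\,1\{\pi_x>4\rho\}\le\pi_x1\{\pi_x>4\rho\}\le12(\sqrt{\pi_x}-\sqrt{\bar\pi_x})^2+1\{\bar\pi_x>2\rho\}.$$
Jensen's inequality, domination and Hoeffding's inequality give
$$\mathbb P(\bar\pi_x>2\rho)\le\frac2\rho\,\mathbb E\big(u_{x+z^+}-\tfrac32\rho\big)_+\le\frac2\rho e^{-\rho^2\ell^d/2}.$$
Together with Lemma 5(a), this yields
$$V_L\le C\big(H_L+\rho^{-1}LD_L+\rho^{-2}e^{-\rho^2\sqrt L/2}\big).$$
Insert this in (4). For large $L$, the new $D_L$ term is absorbed by $-cD_L$. Adding (5) proves (b).

In (c), we have $\lambda S_L(t)\preceq\nu_{\rho(t)}$ and $\rho(t)\ge\rho_*/2$, so the jump part is bounded in the same way. The deaths and the change of $\rho(t)$ together contribute
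$$\frac d{ds}\Big|_{s=0}\operatorname{Ent}\big((\lambda S_L(t))_{\Lambda_r}K_s\,\big|\,\nu_{\rho(t)}K_s\big),$$
where $K_s$ is the pure death semigroup on $\Lambda_r$. This is nonpositive, because Markov kernels decrease relative entropy. ∎

## 4. Small entropy implies stochastic domination

In this section constants may also depend on $\rho^*<1$.

**Lemma 9.** *For every $\theta>0$ there is $K_\theta$ such that the following holds for all large $L$. Suppose that $\rho\le\rho^*$ and $H_L(\lambda|\rho)+L^2D_L(\lambda)\le E$. Let $0<\varepsilon<\sqrt\rho$ and $\sqrt{\rho'}=\sqrt\rho-\varepsilon$. Then there is $\lambda'\preceq\nu_{\rho'}$ with*
$$H_{L/2}(\lambda'|\rho')\le\theta E,\qquad\Gamma(\lambda',\lambda)\le K_\theta E/\varepsilon^2 .$$

*Proof.* Take a large constant $M$, and let $\ell=\lceil L/M\rceil$. Call $x$ *bad* if $|x|\le ML$ and $\bar\pi_x<\rho'$. This event lies in $\mathcal F_x$. Apply Lemma 4 at density $\rho'$, with $q_x=\rho'$ at bad sites and $q_x=\pi_x\wedge\rho'$ elsewhere.

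By (2), $h(q_x|\rho')\le C(\sqrt{\rho'}-\sqrt{q_x})^2$. This is at most $C(\sqrt{\bar\pi_x}-\sqrt{\pi_x})^2$ when $|x|\le ML$, and at most $Ch(\pi_x|\rho)$ for every $x$. Since $\psi_{L/2}(x)\le Ce^{-|x|/L}\psi_L(x)$, Lemma 5(a) gives
$$H_{L/2}(\lambda'|\rho')\le C(M^{-2}+e^{-M})E .$$
Fix $M$ so that this is at most $\theta E$.

It remains to bound the probability that some site is bad. For a block $Q$ put
$$Y_Q=\ell^{-d}\sum_{y\in Q}(\sqrt{\pi_y}-\sqrt\rho)^2 .$$
If $Q(x)=Q$, then $\bar\pi_x=\ell^{-d}\sum_{y\in Q}\mathbb E[\pi_y|\mathcal F_x]$. If $x$ is also bad, Jensen's inequality gives
$$\mathbb E[Y_Q|\mathcal F_x]\ge(\sqrt{\bar\pi_x}-\sqrt\rho)^2>\varepsilon^2 .$$
By Doob's maximal inequality, the probability that this happens for some $x$ is at most $\mathbb EY_Q/\varepsilon^2$. Sum over the blocks contained in $\Lambda_{(M+1)L}$. By (2), the total is at most $\varepsilon^{-2}\ell^{-d}Z_Le^{M+1}E\le K_\theta E/\varepsilon^2$. ∎

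**Proposition 10.** *There is $K=K(p,\rho^*)$ with the following property. Let $0<\rho'<\rho\le\rho^*$ and $E\ge0$. Along a sequence $L\to\infty$, suppose that*
$$H_L^-(\lambda^L|\rho)\le E,\qquad t_L\in[L^2/2,3L^2],\qquad\lambda^LS(t_L)\to\lambda^\infty .$$
*Then*
$$\Gamma(\nu_{\rho'},\lambda^\infty)\le\frac{KE}{(\sqrt\rho-\sqrt{\rho'})^2}.$$

*Proof.* Put $\varepsilon=\sqrt\rho-\sqrt{\rho'}$, $\theta=2^{-d-3}$ and $L_j=2^{-j}L$. Choose $n$ with $\sqrt L/2<L_n\le\sqrt L$. Define
$$E_0=E+\omega(L),\qquad E_{j+1}=\theta E_j+\omega(L_{j+1}).$$
The only properties of $n$ and $\omega$ that we use are
$$L_n\to\infty,\qquad\sum_{j\le n}\omega(L_j)^{1/3}\to0,\qquad L_n^dE_n\to0 .\tag{10}$$
The last holds because $E_n=\theta^nE+\sum_j\theta^{n-j}\omega(L_j)$ and $\theta^n\le L_n^{-d-3}$.

Set $\Sigma=\sum_{j\le n}E_j^{1/3}$ and $\varepsilon_j=\varepsilon E_j^{1/3}/(2\Sigma)$. Subadditivity of the cube root gives $\Sigma\le CE^{1/3}+o(1)$.

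We construct laws $\lambda_j$, densities $\rho_j\in[\rho',\rho]$ and remaining times $T_j\in[L_j^2/2,3L_j^2]$ such that
$$\lambda_j\preceq\nu_{\rho_j},\qquad H_{L_j}(\lambda_j|\rho_j)\le E_j .$$
Start with $\rho_0=\rho$, $T_0=t_L$, and the law $\lambda_0\preceq\lambda^L$ from Lemma 4.

At step $j<n$, run $S_{L_j}$ from $\lambda_j$. Apply Proposition 8(c) with $\rho_*=\rho'$, and then Gronwall's inequality. Up to time $T_j$, both the entropy and the time integral of $D_{L_j}$ are at most $CE_j$. So we can choose $T_{j+1}\in[L_j^2/8,L_j^2/4]$ such that
$$H_{L_j}+L_j^2D_{L_j}\le CE_j\qquad\text{at time }s=T_j-T_{j+1}.$$
Apply Lemma 9 to $\lambda_jS_{L_j}(s)$, at density $\rho_je^{-\beta_{L_j}s}$, with parameters $\theta/C$ and $\varepsilon_j$. This defines $\lambda_{j+1}$ and $\rho_{j+1}$. Since $\lambda_jS_{L_j}(s)\preceq\lambda_jS(s)$,
$$\Gamma\big(\lambda_{j+1}S(T_{j+1}),\lambda_jS(T_j)\big)\le CE_j/\varepsilon_j^2 .\tag{11}$$
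At the end, put $\hat\lambda=\lambda_nS_{L_n}(T_n)$ and $\hat\rho=\rho_ne^{-\beta_{L_n}T_n}$.

Over the whole construction, the square root of the density decreases by at most
$$\sum_j\Big(\varepsilon_j+\tfrac32L_j^2\beta_{L_j}\Big)\le\frac\varepsilon2+2\sum_{|z|>L_n}|z|^2p(z).$$
This is less than $\varepsilon$ for large $L$. So all the densities, including $\hat\rho$, do stay above $\rho'$.

Summing (11) gives
$$\Gamma\big(\hat\lambda,\lambda^LS(t_L)\big)\le C\Sigma^3/\varepsilon^2\le KE/\varepsilon^2+o(1).$$
Proposition 8(c) also gives $H_{L_n}(\hat\lambda|\hat\rho)\le CE_n$. Thus, for each fixed $r$,
$$\operatorname{Ent}(\hat\lambda_{\Lambda_r}|\nu_{\hat\rho})\le Ce^{r/L_n}L_n^dE_n\to0 .$$
By Pinsker's inequality, every limit point of $\hat\lambda$ is a Bernoulli measure of density at least $\rho'$. Lower semicontinuity of $\Gamma$ completes the proof. ∎

## 5. Finding a minorant of small entropy

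**Proposition 11.** *Let $0\le a<m<1$, $\alpha=(m-a)/8$ and $\gamma>0$. There is $\rho\in(a,m)$ such that the following holds for all large $L$.*

*Let $(\mu_t)$ be an eternal solution with $\nu_a\preceq\mu_t$ for all $t$. Suppose that $\langle\mathbb E_{\mu_t}\eta_x\rangle_L\ge m$ on a subset of $[-2L^2,-L^2]$ of measure at least $L^2/2$. Then there are $t\in[-2L^2,-L^2]$ and a law $\lambda$ with*
$$H_L(\lambda|\rho)\le\gamma(\sqrt\rho-\sqrt a)^2,\qquad\Gamma(\lambda,\mu_t)\le1-\alpha .$$

*Proof.* Define levels by
$$\rho_0=\frac{a+m}2,\qquad\varepsilon_j=2^{-j}(\sqrt{\rho_0}-\sqrt a),\qquad\sqrt{\rho_j}=\sqrt a+\varepsilon_j .$$
We will take $\rho=\rho_n$ for a large $n$. Constants may depend on $m$, but not on $n$. The symbol $o(1)$ refers to $L\to\infty$ with $n$ fixed, uniformly in $(\mu_t)$. Blocks have side $\ell=\lceil\sqrt L\rceil$.

**Step 1: an obstacle problem.** For $0\le j<n$ let
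$$\Phi_j(t)=\min\{H_L(\lambda|\rho_j):\ \lambda\preceq\mu_t,\ \lambda\preceq\nu_{\rho_j}\}.$$
The constraint set is compact and contains $\nu_a$. So a minimizer $\lambda_j^t$ exists, and $0\le\Phi_j\le h(a|\rho_j)\le C\varepsilon_j^2$ by (2).

The law $\lambda_j^tS(s)$ is admissible at time $t+s$. Apply Proposition 8(b) with $\rho_*=\rho_n$ and $\rho^*=m$. For large $L$, the two error terms added to $H$ there are at most $\varepsilon_n^2$. Using Gronwall's inequality, we obtain for $s\le L^2$
$$\Phi_j(t+s)\le\Phi_j(t)-c\int_0^sD_L(\lambda_j^tS(r))\,dr+C_2\varepsilon_j^2s/L^2 .$$
Hence the function
$$G(t)=\sum_{j<n}\big(C_2t/L^2-\varepsilon_j^{-2}\Phi_j(t)\big)$$
is nondecreasing, and it increases by at most $Cn$ on $[-2L^2,-L^2]$. Wherever it is differentiable, continuity of $D_L$ gives $G'(t)\ge c\sum_j\varepsilon_j^{-2}D_L(\lambda_j^t)$.

By Markov's inequality and Proposition 8(a), there is a time $t\in[-2L^2,-L^2]$ with
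$$\langle\mathbb E_{\mu_t}\eta_x\rangle\ge m,\qquad L^2D_L(\mu_t)\le C,\qquad\sum_{j<n}\varepsilon_j^{-2}L^2D_L(\lambda_j^t)\le Cn .\tag{12}$$
Fix this $t$. From now on $\pi_x$ and $u_x$ refer to $\mu_t$, and $u_x^j$ is the block density under $\lambda_j^t$.

**Step 2: the minimizer has profile $u\wedge\rho_j$.** By (12) and Lemma 5(c), conditional probabilities and block densities differ by $o(1)$ in weighted mean square. This holds for $\mu_t$ and for each $\lambda^t_j$. Lemma 4 gives $\Phi_j(t)\le H_L^-(\mu_t|\rho_j)$. Since $h(\cdot|\rho_j)$ is uniformly continuous,
$$\langle\mathbb E\,h(u_x^j|\rho_j)\rangle\le\langle\mathbb E\,h(u_x\wedge\rho_j|\rho_j)\rangle+o(1).$$

Couple the two laws monotonically, so that $u^j_x\le u_x$. The function $h(\cdot|\rho_j)$ has second derivative at least $4$, and its minimizer on $[0,u_x]$ is $u_x\wedge\rho_j$. Therefore
$$h(u^j_x|\rho_j)\ge h(u_x\wedge\rho_j|\rho_j)+2(u_x^j-u_x\wedge\rho_j)^2 .$$
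It follows that $\langle\mathbb E(\sqrt{u_x^j}-\sqrt{u_x\wedge\rho_j})^2\rangle=o(1)$.

Define
$$\chi_j(u)=\min\Big\{1,\frac{\sqrt{\rho_j}-\sqrt{u\wedge\rho_j}}{\varepsilon_{j+1}}\Big\}.$$
This function equals $1$ for $u\le\rho_{j+1}$ and $0$ for $u\ge\rho_j$. Apply Lemma 5(b) to each $\lambda_j^t$ and use (12). Uniformly in $|z|\le L/2$,
$$\sum_{j<n}\big\langle\mathbb E(\chi_j(u_{x+z})-\chi_j(u_x))^2\big\rangle\le Cn\frac{|z|^2}{L^2}+o(1).\tag{13}$$

**Step 3: the profile rarely crosses all the levels.** Let $\chi=\frac1n\sum_{j<n}\chi_j$. For any $u,u'$, all but at most two of the numbers $\Delta_j=|\chi_j(u)-\chi_j(u')|$ lie in $\{0,1\}$. So $\sum\Delta_j\le\sum\Delta_j^2+(2\sum\Delta_j^2)^{1/2}$, and (13) gives
$$\langle\mathbb E|\chi(u_{x+z})-\chi(u_x)|\rangle\le C\Big(\frac{|z|^2}{L^2}+\frac{|z|}{L\sqrt n}\Big)+o(1).\tag{14}$$

Let $M\ge1$ and $n\ge4M$. Any $z$ with $|z|\le ML$ is a sum of $n$ steps of length at most $2ML/n$, with partial sums in $\Lambda_{ML}$. For such $z$, the left side of (14) is therefore at most $Ce^M(M^2/n+M/\sqrt n)+o(1)$.

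Consider the random variables
$$A_+=\langle1\{u_x\ge\rho_0\}\rangle,\qquad A_-=\langle1\{u_x\le\rho_n\}\rangle .$$
Pairs with $|x-y|>ML$ have $\psi_L\otimes\psi_L$-mass at most $C/M$. Hence
$$\mathbb E[A_+A_-]\le\sum_{x,y}\psi_L(x)\psi_L(y)\,\mathbb E|\chi(u_x)-\chi(u_y)|\le\frac CM+CM^de^M\Big(\frac{M^2}n+\frac M{\sqrt n}\Big)+o(1).\tag{15}$$
This can be made arbitrarily small by choosing first $M$, then $n$, then $L$.

On the other hand, $\langle\mathbb Eu_x\rangle\ge m-o(1)$ by (12). So $\mathbb EA_+\ge m-\rho_0-o(1)\ge3\alpha$, and
$$\mathbb P(A_+\ge\alpha)\ge2\alpha .$$

**Step 4: the minorant.** Put $\rho=\rho_n$, and consider the random variable $W=\langle h(\pi_x\wedge\rho|\rho)\rangle$. Since $\nu_a\preceq\mu_t$, we have $\mathbb E(a-u_x)_+\le\ell^{-d/2}$. So replacing $\pi_x$ by $u_x\vee a$ changes $W$ by $o(1)$ in $L^1$. After this replacement, the sum is at most $h(a|\rho)A_-\le C\varepsilon_n^2A_-$. By (15), for suitable $M$ and $n$ and all large $L$,
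$$\mathbb E[W;\,A_+\ge\alpha]\le C\alpha^{-1}\varepsilon_n^2\,\mathbb E[A_+A_-]+o(1)\le\alpha\gamma\varepsilon_n^2 .$$
Markov's inequality now gives $\mathbb P(W\le\gamma\varepsilon_n^2)\ge\alpha$.

Set $q_x=\pi_x\wedge\rho$ if the partial sum of $W$ up to and including $x$ is at most $\gamma\varepsilon_n^2$. Otherwise set $q_x=\rho$. Then $q_x$ is $\mathcal F_x$-measurable, and $\langle h(q_x|\rho)\rangle\le\gamma\varepsilon_n^2$ surely. On $\{W\le\gamma\varepsilon_n^2\}$ we have $q_x\le\pi_x$ for all $x$. Lemma 4 provides the required $\lambda$. ∎

## 6. Proofs of Theorems 1, 2(a) and 3(a)

An eternal solution is determined by its values at negative integer times. By the Feller property, the eternal solutions form a compact convex set. Likewise, evolutions started at times tending to $-\infty$ have a subsequence converging to an eternal solution.

By the Krein–Milman theorem, Theorem 1 follows once we show that every *extremal* eternal solution is identically equal to some $\nu_\rho$. We first prove a zero–one law.

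**Lemma 12.** *Let $(\mu_t)$ be an extremal eternal solution and $0<\rho<1$. If $\sup_s\Gamma(\nu_\rho,\mu_s)<1$, then $\nu_\rho\preceq\mu_t$ for all $t$.*

*Proof.* Suppose that $\nu_\rho(f)-\mu_t(f)=3\varepsilon>0$ for some continuous increasing $f$. Put $f_T=S(T)f$. We claim that, as $T\to\infty$,
$$\mu_{t-T}\big(f_T\ge\mu_t(f)+\varepsilon\big)\to0,\qquad\nu_\rho\big(f_T\le\nu_\rho(f)-\varepsilon\big)\to0 .\tag{16}$$

Suppose the first probability stays above $\kappa>0$ along a sequence. Condition $\mu_{t-T}$ on that event, evolve, and pass to a limit. We obtain an eternal solution $(\mu'_s)$ with $\kappa\mu_s'\le\mu_s$ as measures, and $\mu_t'(f)\ge\mu_t(f)+\varepsilon$. This contradicts extremality.

Suppose the second probability stays above $\kappa>0$ along a sequence. Let $L=\sqrt T$, and let $\lambda^L$ be $\nu_\rho$ conditioned on that event. Then $H_L(\lambda^L|\rho)\le\psi_L(0)\log(1/\kappa)\to0$. By Proposition 10, every limit point of $\lambda^LS(T)$ dominates $\nu_{\rho'}$ for all $\rho'<\rho$, and hence dominates $\nu_\rho$. This contradicts $\lambda^L(f_T)\le\nu_\rho(f)-\varepsilon$. So (16) holds.

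Take a continuous increasing $g:\mathbb R\to[0,1]$ that equals $0$ below $\mu_t(f)+\varepsilon$ and $1$ above $\nu_\rho(f)-\varepsilon$. Testing with $g\circ f_T$ and using (16) gives $\Gamma(\nu_\rho,\mu_{t-T})\to1$. This contradicts the hypothesis. ∎

*Proof of Theorem 1.* Let $(\mu_t)$ be extremal, and put
$$a=\max\{\rho:\nu_\rho\preceq\mu_t\text{ for all }t\},\qquad b=\min\{\rho:\mu_t\preceq\nu_\rho\text{ for all }t\}.$$
If $a=b$, then $\mu_t=\nu_a$ for all $t$. Suppose that $a<b$, and let $m=(a+b)/2$.

For each $L$, one of the inequalities $\langle\mathbb E_{\mu_t}\eta_x\rangle_L\ge m$ and $\langle\mathbb E_{\mu_t}\eta_x\rangle_L\le m$ holds on at least half of $[-2L^2,-L^2]$. Exchanging particles and holes if necessary, we may assume that the first does along a sequence $L\to\infty$.

Let $K=K(p,m)$ be the constant of Proposition 10. Apply Proposition 11 with $\gamma=\alpha/(8K)$. It gives a fixed $\rho\in(a,m)$, times $s_L\in[-2L^2,-L^2]$ and laws $\lambda^L$ with
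$$H_L(\lambda^L|\rho)\le\gamma(\sqrt\rho-\sqrt a)^2,\qquad\Gamma(\lambda^L,\mu_{s_L})\le1-\alpha .$$
Define $\rho'>a$ by $\sqrt{\rho'}=(\sqrt a+\sqrt\rho)/2$.

Fix $s\in\mathbb R$. For large $L$ we have $s-s_L\in[L^2/2,3L^2]$. Let $\lambda^\infty$ be a limit point of $\lambda^LS(s-s_L)$. Then $\Gamma(\lambda^\infty,\mu_s)\le1-\alpha$, while Proposition 10 gives $\Gamma(\nu_{\rho'},\lambda^\infty)\le4K\gamma=\alpha/2$. Thus
$$\Gamma(\nu_{\rho'},\mu_s)\le1-\alpha/2\qquad\text{for every }s .$$
By Lemma 12, $\nu_{\rho'}\preceq\mu_t$ for all $t$. This contradicts the definition of $a$. ∎

*Proof of Theorem 2(a).* Every limit point is the value at time $0$ of an eternal solution. ∎

*Proof of Theorem 3(a).* For a local function $f$, the two generators agree on $\tau_xf$ once $|x|$ is large. So every limit point $\mu$ satisfies $\mu(\mathcal Lf)=0$ for all local $f$. Hence $\mu$ is stationary for $S$, and Theorem 1 applies. ∎

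## 7. Proof of Theorem 2(b)

Write $\mu_t=\mu S(t)$.

**Claim.** *For every $\gamma>0$ and all large $L$, there is $t\le L^2/2$ such that $\langle\mathbb E(\pi_x-\rho)^2\rangle_L\le\gamma$ under $\mu_t$.*

The claim implies the theorem. Indeed, for $0<\rho'<\rho_1<\rho$ it gives $H_L^-(\mu_t|\rho_1)\le\gamma/(\rho_1(1-\rho_1))$. Apply Proposition 10 with $t_L=L^2-t$, and let $\gamma\to0$. Every limit point of $\mu_{L^2}$ then dominates $\nu_{\rho'}$, and hence $\nu_\rho$. This conclusion is trivial when $\rho=0$. The same argument for holes gives the reverse domination.

*Proof of the claim.* Fix a large $M$. Proposition 8(a) and the divergence of $\int_0^1dt/t$ give $c_M>0$ with the following property. For every large $L$, there is $t\in[c_ML^2,L^2/(16M^2)]$ with
$$tD_L(\mu_t)\le M^{-3}.$$
Put $k=M\sqrt t\le L/4$.

Fix a nonzero smooth function $\phi_0\ge0$ supported in the unit ball. Let $\phi(y)$ be proportional to $\phi_0(y/k)$, with $\sum_y\phi(y)=1$. Define
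$$A_x=\sum_y\phi(y-x)(\eta_y-\rho),\qquad Y(s)=\langle\mathbb E_{\mu_s}A_x^2\rangle .$$
Then $|A_x|\le1$. The hypothesis gives $Y(0)\to0$, because for bounded $x/L$ the rescaled test functions form a relatively compact family in the uniform norm, with a common compact support.

Write $\nabla_z\phi=\phi(\cdot+z)-\phi$. Smoothness, mean zero and finite variance give
$$\|\nabla_z\phi\|_1\le C\min\{1,|z|/k\},\qquad\|\nabla_z\phi\|_\infty\le C|z|k^{-d-1},\qquad\Big\|\sum_zp(z)\nabla_z\phi\Big\|_1\le Ck^{-2}.$$
With $G_x(y,z)=\mathbb E_{\mu_s}[A_x\eta_y(1-\eta_{y+z})]$, we have
$$\frac d{ds}\mathbb E_{\mu_s}A_x^2=2\sum_{y,z}p(z)\,\nabla_z\phi(y-x)\,G_x(y,z)+O(k^{-2}).$$
If $G_x(y,z)$ is replaced by $G_x(y,e_1)$, the sum becomes $O(k^{-2})$. The cost of this replacement for $|z|>k$ is $O(\beta_k)=O(k^{-2})$.

For $|z|\le k$, only sites with $|y-x|\le2k$ contribute. Exchanging $y+e_1$ and $y+z$ gives
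$$|G_x(y,z)-G_x(y,e_1)|\le2\delta(y+e_1,y+z)+C|z|k^{-d-1}.$$
Summing, we find $Y'(s)\le Ck^{-1}\sqrt{D_L(\mu_s)}+Ck^{-2}$. By Cauchy–Schwarz and Proposition 8(a),
$$Y(t)\le o(1)+C\sqrt t/k+Ct/k^2\le o(1)+C/M .$$

Finally, apply Lemma 5 to $\mu_t$ with $\ell=\lceil\sqrt L\rceil$. Since $L^2D_L(\mu_t)$ is bounded, the weighted mean square of $\pi_x-u_x$ is $o(1)$. The weighted mean square of $u_x-\sum_z\phi(z)u_{x+z}$ is at most $Ck^2D_L(\mu_t)+o(1)\le C/M+o(1)$. Also $\sum_z\phi(z)u_{x+z}=\rho+A_x+O(\ell/k)$. Hence $\langle\mathbb E(\pi_x-\rho)^2\rangle\le C/M+o(1)$. ∎

## 8. Proof of Theorem 3(b)

The cases $\rho=0$ and $\rho=1$ are trivial. Otherwise, take sites tending to infinity and arbitrary times $t$, and translate each site to the origin. The finite set $\mathcal B$ of endpoints of modified pairs is then at distance $R\to\infty$ from the origin. By particle–hole symmetry, it suffices to show that every limit point of $\nu_\rho\bar S(t)$ dominates $\nu_{\rho'}$ for each $0<\rho'<\rho$.

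For $L\ge\operatorname{diam}\mathcal B$, define a semigroup $\bar S_L$ as follows. Jumps of length at most $L$ occur at rate $\min\{p(y-x),\bar p(x,y)\}$. A particle at $x$ dies at rate
$$\beta_L+\sum_y|\bar p(x,y)-p(y-x)| .$$
The coupling of Section 3 shows that $\lambda\bar S_L(s)$ is dominated by both $\lambda\bar S(s)$ and $\lambda S_L(s)$. In particular, $\lambda\preceq\nu_\rho$ implies $\lambda\bar S_L(s)\preceq\nu_{\rho(s)}$.

Repeat the proof of Proposition 8(c) for $\bar S_L$. There are two changes, and both occur only when $\Lambda_r$ meets $\mathcal B$, so that $r\ge R$.

1. Finitely many of the nonnegative rates multiplying the inequality $I_r\le B_r$ have changed. Since $|B_r|\le C/(\rho(1-\rho))$, the upper bound changes by a bounded amount.
2. An extra death at $x\in\Lambda_r$ contributes its rate times $\mathbb E[\eta_x\log(g_r(\eta^x)/g_r(\eta))]$, where $\eta^x$ is $\eta$ with $x$ emptied. This expectation is at most $\mathbb E[\eta_xg_r(\eta^x)/g_r(\eta)]\le\rho/(1-\rho)$.

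Since $\sum_{r\ge R}w_r\le CL^{-d}e^{-R/L}$, Proposition 8(c) holds for $\bar S_L$ with
$$\omega(L)=L^{-d-4}+C'L^{2-d}e^{-R/L}.$$
Here $C'$ depends on the perturbation and on $\rho',\rho$, but not on $R$ or $L$.

If $t\le R$, apply this at the single scale $L=\sqrt R$, starting from $\nu_\rho$. The entropy $H_L$ at time $t$ is at most $C\omega(L)=o(L^{-d})$, and $\rho(t)\to\rho$. So $\nu_\rho\bar S_L(t)\to\nu_\rho$, which suffices.

If $t>R$, run the proof of Proposition 10 with $\bar S$ and $\bar S_L$ in place of $S$ and $S_L$. Take $L=\sqrt t$, $\lambda^L=\nu_\rho$ and $E=0$, and choose $n$ with $\sqrt R/2<L_n\le\sqrt R$. We need only check (10) for the new term in $\omega$. The $L_j$ form a geometric sequence and $d\ge3$, so
$$\sum_j\big(L_j^{2-d}e^{-R/L_j}\big)^{1/3}\le CR^{(2-d)/3}\to0 .$$
Since $\theta^{n-j}=(L_n/L_j)^{d+3}$, we also have
$$L_n^d\sum_j\theta^{n-j}L_j^{2-d}e^{-R/L_j}=L_n^{2d+3}\sum_jL_j^{-2d-1}e^{-R/L_j}\le CR^{1/2-d}\to0 .$$
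Thus $\Gamma(\nu_{\rho'},\lambda^\infty)=0$ for every limit point $\lambda^\infty$, which proves the uniform limit.

Any Cesàro limit point of $\nu_\rho\bar S(t)$ as $t\to\infty$ is stationary for $\bar S$. By the uniform limit, its distant translates converge to $\nu_\rho$. ∎
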